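\documentclass[12pt, oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[scale=0.8]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Cs}{\mathrm{C}^*}
\newcommand{\Her}{\mathrm{Her}}
\newcommand{\sa}{\mathrm{sa}}
\newcommand{\T}{\mathrm{T}}
\newcommand{\V}{\mathrm{V}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Generators, real rank zero, and stable rank one]{On generators of C*-algebras of real rank zero or stable rank one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It is shown that a separable C*-algebra whose quasitraces are traces (for instance, an exact one) is singly generated if it has real rank zero, or if it is simple and has stable rank one. In both cases a generic element is a generator. No comparison property is assumed.
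\end{abstract}

\maketitle

\section{Introduction}

Kadison's generator problem (\cite{Kadison}), whether a von Neumann algebra with separable predual always has a single generator, was recently answered affirmatively in \cite{OpenAI-gen}. For separable C*-algebras the answer depends on the algebra. It is affirmative for unital $\mathcal Z$-stable algebras (\cite{TW}) and for simple unital AH algebras with diagonal maps (\cite{LNR}), but Elliott, Li, and Niu constructed a simple unital AH algebra with no single generator (\cite{ELN-AH}). They asked whether the two classical conditions of low rank exclude such examples. Is a simple separable C*-algebra singly generated if it has stable rank one, or real rank zero? Can simplicity be dropped in the second case?

The same authors went on to find an explicit generator of $\Cs_r(\mathbb F_2)$ (\cite{ELN-F2}), and to prove single generation for simple separable unital C*-algebras with traces and with strict comparison by traces (\cite{ELN-Z}). The paper \cite{ELN-Z}, which is the closest to the present one, also shows that generators are dense in a separable unital pure C*-algebra which has both real rank zero and stable rank one, provided that its quasitraces are traces. For other results under regularity hypotheses, see \cite{Thiel-Z}, \cite{BCC}, and \cite{Ma}. The examples without strict comparison in \cite{LNR} and \cite{ELN-cp} are treated through their concrete models.

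In this paper, both questions are answered affirmatively for C*-algebras \emph{whose quasitraces are traces}. By this we mean that every bounded $2$-quasitrace on a hereditary sub-C*-algebra is a trace.

\begin{thm}\label{main-rr}
Let $A$ be a separable C*-algebra of real rank zero whose quasitraces are traces. Then $A$ is singly generated. Moreover, $\{g\in A:\Cs(g)=A\}$ is a dense $G_\delta$ subset of $A$.
\end{thm}

\begin{thm}\label{main-sr}
The same conclusions hold for every simple separable C*-algebra of stable rank one whose quasitraces are traces.
\end{thm}

The algebras need not be unital, and nothing is assumed about comparison, divisibility, or the shape of the trace simplex. By Haagerup's theorem (\cite{Haagerup}), the hypothesis on quasitraces is automatic for exact C*-algebras, and so in particular for nuclear ones.

\begin{cor}
A separable exact C*-algebra which has real rank zero, or which is simple and has stable rank one, is generated by a generic element.
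\end{cor}

In the unital case, the conclusion says that the generator rank of \cite{Thiel-gr} is at most one.

The proof is a reduction to the free groups, for which single generation is known and is used here as an input. Given unitaries $x_1,\dots,x_m$, one finds unitaries $w_j$ such that both $(w_j)$ and $(x_jw_j)$ are approximately free Haar tuples for all traces at once. Since $x_j=(x_jw_j)w_j^*$, a bounded number of elements generate the $x_j$ up to errors of small trace (Section \ref{sec-free}). These errors must then be stored in a bounded number of further elements. In \cite{BCC} and \cite{ELN-Z}, such errors are stored by means of strict comparison. In Section \ref{sec-small} it is shown that an inequality between large multiples of Cuntz classes is enough. Stable rank one is reduced to real rank zero in Section \ref{sec-sr}.

\section{Free groups, quasitraces, and real rank zero}

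\subsection{Notation}
Write $A^\dagger$ for $A$ with a new unit adjoined, and $\Her(a)=\overline{aAa}$. Cuntz subequivalence is denoted by $\precsim$, the Cuntz class of $a$ by $[a]$, and compact containment by $\ll$. The basic facts of \cite[Section 2]{Rordam} are used freely. For a projection $p$, the symbol $[p]$ also denotes its class in the Murray--von Neumann semigroup $\V(A)$; inequalities between classes of projections have the same meaning in both semigroups. If $A$ is unital, with tracial state space $\T(A)$, put
$$|y|_\T=\sup_{\tau\in\T(A)}|\tau(y)|\quad\text{and}\quad \|y\|_2=\sup_{\tau\in\T(A)}\tau(y^*y)^{1/2}.$$
Both are zero if $\T(A)$ is empty.

Call a C*-algebra \emph{$n$-generated} if it is generated by $n$ self-adjoint elements. Finite-dimensional C*-algebras are $2$-generated, and the abelian ones are $1$-generated. Call $A$ \emph{locally $n$-generated} if every finite subset of $A$ is contained, to within any given tolerance, in an $n$-generated sub-C*-algebra.

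For $x\in A$ and $\eps>0$, the set
\begin{equation}\label{open-set}
\{(a,b)\in A_\sa^2:\ \dist(x,\Cs(a,b))<\eps\}
\end{equation}
is open. By Baire's theorem, the two main theorems will follow once these sets are shown to be dense for all positive contractions $x$.

\subsection{Free groups}
The algebras $\Cs_r(\mathbb F_m)$ are singly generated (\cite[Corollary 1.4 and the paragraphs following Theorem 1.7]{ELN-Z}). Only the following consequence is needed. It also follows from single generation of $L(\mathbb F_m)$ (\cite{OpenAI-gen}) and the Kaplansky density theorem.

\begin{thm}[\cite{OpenAI-gen}, \cite{ELN-Z}]\label{free-input}
Let $u_1,\dots,u_m$ be free generators of $\mathbb F_m$, and let $\delta>0$. There are self-adjoint elements $Z_1,Z_2\in\mathbb C[\mathbb F_m]$ and noncommutative polynomials $P_j$ such that
$$\|u_j-P_j(Z_1,Z_2)\|_{l^2(\mathbb F_m)}<\delta,\quad j=1,\dots,m.$$
\end{thm}

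\subsection{Quasitraces}
The hypothesis on quasitraces enters only through the next standard lemma. If the quasitraces of $A$ are traces, the lemma applies to the unital corners of $A$, and to $D^\dagger$ for every hereditary sub-C*-algebra $D\subseteq A$.

\begin{lem}\label{stable-comp}
Let $E$ be a unital C*-algebra whose normalized $2$-quasitraces are traces. Let $y_1,\dots,y_m\in E$ and $\eps>0$, and suppose that $\|y_j\|_2\leq\eps/(3m)$ for all $j$. Then, for some $k\geq1$,
\begin{equation}\label{multiple}
2km\Big[\big(\textstyle\sum_jy_jy_j^*-\eps^2\big)_+\Big]\leq k[1].
\end{equation}
\end{lem}

\begin{proof}
Put $a=\sum_jy_jy_j^*$. Let $d$ be a state on the Cuntz semigroup $\mathrm W(E)$ with $d([1])=1$. Its lower semicontinuous regularization is the dimension function $\mathrm d_\tau$ of a normalized $2$-quasitrace $\tau$ (\cite[Proposition 4.1]{Rordam} and \cite{BH}), and $\tau$ is a trace. Hence
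$$d([(a-\eps^2)_+])\leq\mathrm d_\tau((a-\eps^2/2)_+)\leq\frac{2\tau(a)}{\eps^2}<\frac1{2m}.$$
By \cite[Proposition 2.1]{OPR}, a class $\xi\in\mathrm W(E)$ with $d(\xi)<1$ for all such $d$ satisfies $(k+1)\xi\leq k[1]$ for some $k$. Apply this to $\xi=2m[(a-\eps^2)_+]$.
\end{proof}

\subsection{Real rank zero}
Let $A$ have real rank zero. Its quotients and hereditary sub-C*-algebras have real rank zero and have approximate units of projections (\cite{BP}). The semigroup $\V(A)$ has the Riesz refinement property (\cite{Zhang}, \cite{AP}). Two consequences will be used repeatedly.

\begin{enumerate}
\item[(R1)] Given a projection $e$, a finite set $Y\subseteq A$, and $\eta>0$, there is a finite decomposition $e=\sum_\alpha e_\alpha$ into projections such that each $e_\alpha ye_\alpha$, $y\in Y$, is within $\eta$ of $\mathbb Ce_\alpha$.
\item[(R2)] Let $e$ be a projection in a finite-dimensional abelian sub-C*-algebra $C$, and let $[e]=\sum_j\xi_j$ in $\V(A)$. Then $e=\sum_je_j$, where the $e_j$ are projections commuting with $C$ and $[e_j]=\xi_j$.
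\end{enumerate}
For (R1), one may assume that $Y\subseteq A_\sa$. Approximate one compression $eye$ by an element with finite spectrum, and continue with the next element of $Y$ in each spectral corner. For (R2), apply refinement to the $\xi_j$ and the minimal projections of $C$ under $e$.

Call a unital C*-algebra \emph{$n$-large} if it has a unital finite-dimensional sub-C*-algebra all of whose simple summands have matrix size at least $n$. The zero algebra is allowed. The following theorem is a variant of the divisibility results of Perera and R\o rdam (\cite{PR}). It is proved in the appendix.

\begin{thm}\label{split}
Let $A$ be a unital C*-algebra of real rank zero, let $\mathcal F\subseteq A$ be finite, and let $\eps>0$ and $n\geq2$. There are a projection $q$ and a finite-dimensional sub-C*-algebra $F_0$ with unit $1-q$ such that $qAq$ is $n$-large and
$$\dist(x,F_0\oplus qAq)<\eps,\quad x\in\mathcal F.$$
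One may also require that $\|qx-x\|<\eps$ for each $x\in\mathcal F$ which vanishes in all representations of $A$ of dimension less than $n$.
\end{thm}

\section{Free Haar unitaries and generation in trace}\label{sec-free}

\begin{thm}\label{trace-gen}
Let $A$ be a unital C*-algebra of real rank zero, let $x_1,\dots,x_m\in A$ be unitaries, and let $\delta>0$. There are a $6$-generated sub-C*-algebra $B\subseteq A$ and elements $b_j\in B$ such that $\|x_j-b_j\|_2<\delta$ for all $j$.
\end{thm}

The free tuples are produced by a discrete version of the free unitary Brownian motion of \cite{Biane}. Its increments are assembled from small pieces chosen one after another, in the manner of Popa (\cite{Popa}). In the first three lemmas, $A$ is unital, has real rank zero, has no non-zero finite-dimensional representation, and has a tracial state.

\begin{lem}\label{first-moment}
Given a projection $e\in A$, a finite set $Y\subseteq A$, and $\eps>0$, there is a unitary $z$ of $eAe$ such that $|z^2|_\T$, $|zy|_\T$, and $|z^*y|_\T$ are less than $\eps$ for all $y\in Y$.
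\end{lem}

\begin{proof}
By (R1), working in each corner $e_\alpha Ae_\alpha$ with a smaller tolerance, it is enough to treat $Y=\{1\}$.

Let $I\subseteq eAe$ be the common kernel of the representations of dimension at most two. For $\tau\in\T(A)$, the algebra $\pi_\tau(A)''$ has no type I summand, and so neither has its corner by $\pi_\tau(e)$. Since $eAe/I$ is subhomogeneous, $\pi_\tau(I)$ is weakly dense in this corner. Dini's theorem, applied to an increasing approximate unit of $I$, gives a positive contraction $a\in I$ with $|e-a|_\T<\eps/2$.

By Theorem \ref{split}, there is a projection $q\leq e$ such that $qAq$ is $3$-large and $\|qa-a\|<\eps/2$. Then $|e-q|_\T<\eps$. Take a cyclic permutation matrix in each summand of the finite-dimensional sub-C*-algebra of $qAq$. These matrices and their squares have trace zero. Their sum with $e-q$ is the desired unitary.
\end{proof}

\begin{lem}\label{average}
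Given a finite set $Y\subseteq A$ and $\eps>0$, there are unitaries $u_1,\dots,u_K$ such that the map $\Theta(y)=\frac1K\sum_ku_kyu_k^*$ satisfies $\|\Theta(y)\|_2<|y|_\T+\eps$ for all $y\in Y$.
\end{lem}

\begin{proof}
Such averages preserve $|\cdot|_\T$, do not increase $\|\cdot\|_2$, and are closed under composition. So it is enough to treat one element $y$. For each $\tau$, the closed convex hull in $L^2(\tau)$ of the unitary conjugates of $y$ contains the centre-valued trace of $\pi_\tau(y)$, whose norm is at most $|y|_\T$. The function $(\Theta,\tau)\mapsto\tau(\Theta(y)^*\Theta(y))$ is convex in the convex combination $\Theta$ of inner automorphisms, and is continuous and affine in $\tau$. The minimax theorem gives one $\Theta$ which works for all $\tau$, and its weights may be taken rational.
\end{proof}

\begin{lem}\label{increment}
Given a finite set $Y\subseteq A$ and $\eps>0$, there is $h\in A_\sa$ such that $|h^4|_\T\leq3^4$ and, for all $y,y'\in Y$,
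$$|hy|_\T<\eps,\qquad|(h^2-1)y|_\T<\eps,\qquad|hyhy'|_\T<|y|_\T\|y'\|+\eps.$$
\end{lem}

\begin{proof}
Assume that $1\in Y$. In this proof, $\approx$ indicates an error which can be made arbitrarily small, uniformly in $\tau\in\T(A)$. Choose $u_1,\dots,u_K$ and $\Theta$ by Lemma \ref{average}, with a small tolerance. Apply (R1), with a small $\eta$, to the elements $u_kyu_l^*$, $y\in Y$, to obtain $1=\sum_\alpha e_\alpha$. Put $E(x)=\sum_\alpha e_\alpha xe_\alpha$.

Order the triples $\gamma=(k,l,\alpha)$ lexicographically. Choose unitaries $z_\gamma\in e_\alpha Ae_\alpha$ in this order by Lemma \ref{first-moment}, and put
$$\xi_\gamma=\frac1{\sqrt2K}u_k^*z_\gamma u_l,\qquad h=\sum_\gamma(\xi_\gamma+\xi_\gamma^*).$$
The number of triples is fixed before these choices are made. At each step one can make $|z_\gamma^2|_\T$, $|\xi_\gamma x|_\T$, and $|\xi_\gamma^*x|_\T$ as small as desired, for any finitely many elements $x$ formed from $Y$ and the earlier $\xi_{\gamma'}$. Thus $\tau(hy)\approx0$, and the terms of $\tau(hyhy')$ which involve two different triples are negligible.

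For a single triple, the choice of the $e_\alpha$ gives
$$\tau(\xi_\gamma y\xi_\gamma^*y')=\frac1{2K^2}\tau\big(z_\gamma(u_lyu_l^*)z_\gamma^*(u_ky'u_k^*)\big)\approx\frac1{2K^2}\tau\big(e_\alpha(u_lyu_l^*)e_\alpha(u_ky'u_k^*)\big).$$
The same holds for $\tau(\xi_\gamma^*y\xi_\gamma y')$, with $k$ and $l$ interchanged. The terms $\tau(\xi_\gamma y\xi_\gamma y')$ and $\tau(\xi_\gamma^*y\xi_\gamma^*y')$ are approximately bounded multiples of $\tau(z_\gamma^2)$ and of its conjugate. Each error due to (R1) is at most a constant depending on $Y$ times $\eta\tau(e_\alpha)/K^2$, so these errors add up to $O(\eta)$. Therefore
$$\tau(hyhy')\approx\tau\big(E(\Theta(y))\,\Theta(y')\big).$$
The right side equals $\tau(y')$ if $y=1$, and in general its modulus is at most $\|\Theta(y)\|_2\|y'\|$. This proves the three displayed estimates of the lemma.

For the fourth moment, group the summands of $h$ according to $(k,l)$. There are $K^2$ groups, each with sum of norm at most $\sqrt2/K$. Let $\zeta$ be the sum of one group and $S$ the sum of the earlier groups. The choices above can also ensure that $|S\zeta|_\T$ and $|S^3\zeta|_\T$ are at most $1/(4K^2)$. Then each group increases $\tau(S^2)$ by at most $3/K^2$, so that $\tau(S^2)\leq3$ throughout, and
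$$\tau((S+\zeta)^4)-\tau(S^4)\leq\frac1{K^2}+6\|\zeta\|^2\tau(S^2)+4\|\zeta\|^3\tau(S^2)^{1/2}+\|\zeta\|^4\leq\frac{61}{K^2}.$$
Hence $\tau(h^4)\leq61$.
\end{proof}

Call a tuple $v=(v_1,\dots,v_m)$ of unitaries \emph{$(L,\eps)$-free} if $|W(v)|_\T\leq\eps$ for every non-trivial reduced word $W\in\mathbb F_m$ of length at most $L$.

\begin{lem}\label{liberation}
For all $m$, $L$, and $\eps>0$, there is $n$ with the following property. If $A$ is an $n$-large unital C*-algebra of real rank zero and $x_1,\dots,x_m\in A$ are unitaries, then there are unitaries $w_j\in A$ such that $w=(w_j)$ and $xw=(x_jw_j)$ are both $(L,\eps)$-free.
\end{lem}

\begin{proof}
Let us first find $w$ when $A$ has no non-zero finite-dimensional representation. One may assume that $\T(A)\neq\varnothing$. For a tuple $w$ of unitaries, let $\nu_\ell(w)$ be the maximum of $|W(v)|_\T$ over $v\in\{w,xw\}$ and the non-trivial reduced words $W$ of length at most $\ell$. Put $\nu_0=0$.

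Fix $w$ and $0<t\leq1/L$. Let $Y$ consist of the words of length at most $L$ in $w$ and those in $xw$, including $1$. Choose $h_1,\dots,h_m$ successively by Lemma \ref{increment}, with tolerance $t^2$. When choosing $h_j$, enlarge $Y$ by the elements $yh_{j'}y'$ with $y,y'\in Y$ and $j'<j$. Then $|h_jyh_{j'}y'|_\T<t^2$ whenever $j\neq j'$. Put $w_j'=w_je^{ith_j}$.

Let $W$ be cyclically reduced of length $\ell$, where $1\leq\ell\leq L$. For $v\in\{w,xw\}$ and $\tau\in\T(A)$, consider
$$\phi(s)=\tau\big(W(v_1e^{ish_1},\dots,v_me^{ish_m})\big).$$
Differentiation inserts $ih_j$ just after a letter $v_j$, or $-ih_j$ just before a letter $v_j^{-1}$. Hence $|\phi'(0)|\leq\ell t^2$, and $|\phi'''(s)|\leq27\ell^3$ by H\"older's inequality. The number $\phi''(0)/2$ is a sum of terms of two kinds. Each letter contributes $-\tau(h_j^2y)/2$, where $y$ is a cyclic permutation of $W(v)$; this is within $t^2$ of $-\phi(0)/2$. Each pair of letters contributes a term $\pm\tau(h_jyh_{j'}y')$, where $y$ and $y'$ are the two arcs of the cyclic word between the points of insertion. If $j\neq j'$, this term has modulus less than $t^2$. If $j=j'$, the two points of insertion are distinct, since $W$ is cyclically reduced. Then $y$ is a non-trivial reduced word of length less than $\ell$, and the term has modulus at most $\nu_{\ell-1}(w)+t^2$.

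Every non-trivial word is conjugate to a cyclically reduced one which is no longer. So Taylor's formula gives
$$\nu_\ell(w')\leq(1-t^2/2)\nu_\ell(w)+L^2t^2\nu_{\ell-1}(w)+Ct^3,\quad1\leq\ell\leq L,$$
where $C$ depends only on $L$. The function $\Phi=\sum_{\ell=1}^L(4L^2)^{-\ell}\nu_\ell$ therefore satisfies
$$\Phi(w')\leq(1-t^2/4)\Phi(w)+Ct^3.$$
Taking the infimum over $w$, one has $\inf\Phi\leq4Ct$. Since $t$ is arbitrarily small, $\inf\Phi=0$, as desired.

Now suppose that the lemma fails, with a counterexample $(A_n,x^{(n)})$ for each $n$. The algebra $A=\prod A_n/\bigoplus A_n$ has real rank zero. It admits a unital homomorphism from $\mathrm M_k\oplus\mathrm M_{k+1}$ for every $k$, and so has no non-zero finite-dimensional representation. Apply the first part to $A$ and $x=(x^{(n)})$, with $\eps/2$, and lift $w$ to tuples of unitaries $w^{(n)}$. For each $n$, some word and some $\tau_n\in\T(A_n)$ violate the required bound. The limit of the $\tau_n$ along a free ultrafilter is a tracial state of $A$ which contradicts the choice of $w$.
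\end{proof}

\begin{proof}[Proof of Theorem \ref{trace-gen}]
Choose $Z_1,Z_2,P_j$ by Theorem \ref{free-input}, with tolerance $\delta/4$. The element $|u_j-P_j(Z_1,Z_2)|^2$ of $\mathbb C[\mathbb F_m]$ is a scalar less than $\delta^2/16$ plus a linear combination of non-trivial words. Hence there are $L$ and $\eps$ such that every $(L,\eps)$-free tuple $v$ satisfies
$$\|v_j-P_j(Z_1(v),Z_2(v))\|_2<\delta/4.$$
Let $n$ be given by Lemma \ref{liberation}. By Theorem \ref{split} and polar decomposition, each $x_j$ is within $\delta/4$ of an element $f_j+x_j'\in F_0\oplus qAq$, where $qAq$ is $n$-large and $x_j'$ is a unitary of $qAq$. Choose $w$ in $qAq$ such that $w$ and $v=x'w$ are $(L,\eps)$-free. Let $B$ be generated by
$$F_0\oplus\mathbb Cq,\quad Z_1(v),\quad Z_2(v),\quad Z_1(w),\quad Z_2(w).$$
Then $B$ is $6$-generated, and contains elements $c_j,d_j$ with $\|v_j-c_j\|_2<\delta/4$ and $\|w_j-d_j\|_2<\delta/4$. Replace $c_j$ by $c_j\max(1,|c_j|)^{-1}$. For each $\tau$, this is the nearest point to $c_j$ in $L^2(\tau)$ of the operator norm unit ball, and so the distance to $v_j$ does not increase. Now $\|c_j\|\leq1$, and $\|x_j'-c_jd_j^*\|_2<\delta/2$. Take $b_j=f_j+c_jd_j^*$.
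\end{proof}

\section{Elements of small trace}\label{sec-small}

\begin{thm}\label{storage}
Let $A$ be a unital C*-algebra of real rank zero. Suppose that $y_1,\dots,y_m\in A$ and $\eps>0$ satisfy \eqref{multiple} for some $k\geq1$. Then there is a $7$-generated sub-C*-algebra $B\subseteq A$ with $\dist(y_j,B)<2\eps$ for all $j$.
\end{thm}

There is no control on $k$, and a matrix implementing \eqref{multiple} has $2k^2m$ entries. The point is that a suitably chosen such matrix has its entries in a sub-C*-algebra with a bounded number of generators.

\begin{lem}\label{witness}
Let $A$ be a unital C*-algebra of real rank zero, and let $r\in A$ be a projection with $s[r]\leq k[1]$. Let $F\subseteq A$ be a unital finite-dimensional sub-C*-algebra whose summands have size at least $2sk$. There is a sub-C*-algebra $B$, generated by $F$ and three self-adjoint elements, such that $r\in B$ and $s[r]\leq k[1]$ in $\V(B)$.
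\end{lem}

\begin{proof}
Let $e^\alpha_{ij}$ be matrix units for $F$, and put
\begin{equation}\label{columns}
f=\sum_\alpha e^\alpha_{11},\qquad t_l=\sum_\alpha e^\alpha_{1l}.
\end{equation}
Then $f$ is full, and $t_lt_{l'}^*=\delta_{ll'}f$ for $l,l'\leq2sk$.

By refinement, there are finitely many classes $\xi_{ij\beta}\leq[f]$, where $i\leq s$ and $j\leq k$, such that
$$\sum_{j,\beta}\xi_{ij\beta}=[r]\quad\text{for each }i,\qquad\sum_{i,\beta}\xi_{ij\beta}\leq[1]\quad\text{for each }j.$$
Repeated use of (R2) gives a finite-dimensional abelian sub-C*-algebra $C$ containing projections $p_{ij\beta}$ and $q_{ij\beta}$ of class $\xi_{ij\beta}$, with $\sum_{j,\beta}p_{ij\beta}=r$ and $\sum_{i,\beta}q_{ij\beta}\leq1$. Choose partial isometries $v_{ij\beta}$ and $w_{ij\beta}$ with ranges $p_{ij\beta}$ and $q_{ij\beta}$, and with a common source under $f$. Put
$$v_{ij}=\sum_\beta v_{ij\beta},\qquad w_{ij}=\sum_\beta w_{ij\beta}.$$
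List these $2sk$ elements of $Af$ as $c_1,\dots,c_{2sk}$, and put $c=\sum_lc_lt_l$.

Let $B=\Cs(F,C,c)$. It contains $c_l=ct_l^*$, and hence also $v_{ij\beta}=p_{ij\beta}v_{ij}$ and $w_{ij\beta}=q_{ij\beta}w_{ij}$. Therefore $s[r]=\sum[p_{ij\beta}]=\sum[q_{ij\beta}]\leq k[1]$ in $\V(B)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{storage}]
Put $a=\sum_jy_jy_j^*$ and $s=2km$. Choose a projection $r\in\Her((a-\eps^2)_+)$ with $\|(1-r)a(1-r)\|<2\eps^2$. Then $\|y_j-ry_j\|<\sqrt2\eps$ and $s[r]\leq k[1]$. Choose a $k\times s$ matrix $V$ over $A$ with $V^*V=r\otimes1_s$.

Apply Theorem \ref{split}, with $n=2sk$, to $r$, the $y_j$, and the entries of $V$. If the tolerance is small enough, there is a projection $r'\in qAq$ close to $qrq$ such that $s[r']\leq k[q]$, and each $ry_j$ is within $\eps/2$ of an element $f_j+y_j'$, where $f_j\in F_0$ and $y_j'\in r'Aq$. Let $F=\bigoplus_\alpha\mathrm M_{n_\alpha}$ be unital in $qAq$, with all $n_\alpha\geq2sk$. Let $B_0\subseteq qAq$ be given by Lemma \ref{witness} for $F$ and $r'$.

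Since $mn_\alpha\leq s\lfloor n_\alpha/k\rfloor$, one has $mn_\alpha[r']\leq n_\alpha[q]$ in $\V(B_0)$. Choose an $n_\alpha\times mn_\alpha$ matrix $V_\alpha$ over $B_0$ with $V_\alpha^*V_\alpha=r'\otimes1$. Let $Y_\alpha$ be the column with the $mn_\alpha$ entries $y_j'e^\alpha_{l1}$. The column $V_\alpha Y_\alpha$ has only $n_\alpha$ entries $z_{\alpha l}\in Ae^\alpha_{11}$. Put
$$z=\sum_{\alpha,l}z_{\alpha l}e^\alpha_{1l}.$$
The algebra $B=\Cs(F_0,B_0,z)$ contains $z_{\alpha l}=ze^\alpha_{l1}$. Hence it contains the entries of $Y_\alpha=V_\alpha^*(V_\alpha Y_\alpha)$, and so also $y_j'=\sum_{\alpha,l}(y_j'e^\alpha_{l1})e^\alpha_{1l}$. Since $F_0\oplus F$ is $2$-generated, $B$ is $7$-generated.
\end{proof}

\section{C*-algebras of real rank zero are singly generated}

The matrix argument in the next lemma is classical (compare \cite{OZ}). The passage from corners to density which follows it is modelled on \cite{ELN-Z}.

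\begin{lem}\label{local-two}
A unital C*-algebra $A$ of real rank zero whose quasitraces are traces is locally $2$-generated.
\end{lem}

\begin{proof}
Given unitaries $x_1,\dots,x_m$ and $\eps>0$, apply Theorem \ref{trace-gen} with $\delta=\eps/(3m)$. By Lemma \ref{stable-comp}, Theorem \ref{storage} applies to $y_j=x_j-b_j$. Since the unitaries span $A$, it follows that $A$ is locally $13$-generated. The same holds for every corner of $A$.

Now approximate a given finite set in $F_0\oplus qAq$, where $qAq$ has a unital finite-dimensional sub-C*-algebra $F$ with summands of size at least $15$. Use the notation \eqref{columns} for $F$. The algebra $qAq$ is generated by $F$ and $fAf$. So the finite set is approximately contained in $\Cs(F_0\oplus F,z_1,\dots,z_{13})$ for some $z_k\in(fAf)_\sa$.

Let $a$ be a linear combination of the diagonal matrix units of $F_0\oplus F$ with distinct non-zero real coefficients. With $\alpha$ running over all summands of $F_0\oplus F$, put
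$$b=\sum_\alpha\sum_{l\geq2}(e^\alpha_{1l}+e^\alpha_{l1})+\sum_{k=1}^{13}(t_2^*z_kt_{k+2}+t_{k+2}^*z_kt_2).$$
Then $\Cs(a,b)$ contains the diagonal matrix units, the elements $e^\alpha_{1l}=e^\alpha_{11}be^\alpha_{ll}$ for $l\geq2$, and finally $z_k=t_2bt_{k+2}^*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-rr}]
Let $a,b,x\in A_\sa$ and $\eps>0$. Let us move $(a,b)$ into the set \eqref{open-set} by an arbitrarily small perturbation. Compressing by a projection from an approximate unit, one may assume that $A$ is unital. By real rank zero and (R1), one may then assume that
$$a=\sum_i\lambda_ie_i,\qquad e_ibe_i=\mu_ie_i,$$
where the projections $e_i$ have sum $1$ and the $\lambda_i$ are distinct and non-zero.

Fix $i<j$ and $\eta>0$, and put $y=e_ibe_j$. Choose a projection $p\in\Her((y^*y-\eta^2)_+)$ with $\|y-yp\|\leq2\eta$. Since $py^*yp\geq\eta^2p$, the element $yp$ has a range projection $p'\leq e_i$ in $A$, equivalent to $p$. Put
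$$y'=yp+\eta(e_i-p')x(e_j-p).$$
The closed ideal generated by $y'$ contains $y'p=yp$, hence $p$ and $p'$, and hence $e_ixe_j$. Replace $y$ and $y^*$ in $b$ by $y'$ and $y'^*$, and do this for all $i<j$. Afterwards $e_ixe_j$ lies in the closed span of $(e_iAe_i)(e_ibe_j)(e_jAe_j)$ whenever $i\neq j$.

Thus $x$ is within $\eps$ of the C*-algebra generated by the off-diagonal blocks of $b$ and finitely many elements of the corners $e_iAe_i$. By Lemma \ref{local-two}, two self-adjoint elements $a_i,b_i$ of each corner suffice. Put
$$a'=a+t\sum_ia_i,\qquad b'=b+t\sum_ib_i.$$
For small $t>0$, the $e_i$ are spectral projections of $a'$ belonging to $\Cs(a')$. Hence $\Cs(a',b')$ contains all $a_i$, $b_i$, and $e_ibe_j$, and $\dist(x,\Cs(a',b'))<\eps$.
\end{proof}

\section{From stable rank one to real rank zero}\label{sec-sr}

Fu (\cite{Fu}) showed that the sequence algebra of a simple separable C*-algebra of stable rank one has real rank zero modulo the sequences which vanish in trace. Here smallness in the Cuntz semigroup is needed, in the spirit of the Cuntz-null sequences of \cite{FL}. To obtain it, we dilate a self-adjoint element to an invertible one, and then remove the added coordinates one at a time, as in Lanczos tridiagonalization. Recall that stable rank one passes to matrix algebras and to hereditary sub-C*-algebras.

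\begin{thm}\label{gap}
Let $A$ have stable rank one, let $p\in A_+$ be full, and let $\eps>0$. Let $c=\lambda+d\in A^\dagger$, where $d\in A_\sa$, $\lambda\in\mathbb R$, and $|\lambda|\geq\eps$. There is a self-adjoint element $c'\in c+A$ such that
$$\|c'-c\|\leq2\eps\quad\text{and}\quad(\eps-|c'|)_+\precsim p.$$
\end{thm}

\begin{proof}
Put $h=(\eps-|c|)_+\in A$, so that $c^2+h^2\geq\eps^2/2$. Let $S_k\in\mathrm M_k(\mathbb C)$ have entries $1$ next to the diagonal and $0$ elsewhere. Let $\iota_k$ be the last standard basis column of $\mathbb C^{k+1}$, and put
$$H_k=\Her(h\oplus(p\otimes1_k))\subseteq\mathrm M_{k+1}(A).$$
Note that $c\oplus S_k$ multiplies $H_k$ into itself. Consider the following statement, for $k\geq1$.
\begin{enumerate}
\item[$(*_k)$] There are a self-adjoint $T\in(c\oplus S_k)+H_k$ and an element $G\in1+H_k$ such that the $(k+1)\times(k+2)$ matrix $(T\ \ G\iota_k)$ is right invertible over $A^\dagger$.
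\end{enumerate}

We assert that $(*_k)$ holds for some $k$. Since $p$ is full, there is a column $w$, of some length $L$ and with entries in $\overline{pA}$, such that $\|w\|\leq1$ and $w^*w$ acts as a unit on $d$ and $h$ to within any given tolerance. The square of
$$T_0=\begin{pmatrix}c&hw^*\\wh&-\lambda1_L-wdw^*\end{pmatrix}$$
is then as close as desired to
$$(c^2+h^2)\oplus\big(\lambda^2(1-ww^*)+w(c^2+h^2)w^*\big)\geq\eps^2/2.$$
So $T_0\oplus\lambda1_L$ may be taken invertible. The matrix $S_{2L}$ has $L$ positive and $L$ negative eigenvalues, and is therefore congruent to $(-\lambda1_L)\oplus\lambda1_L$. Applying this scalar congruence to the last $2L$ coordinates gives $(*_{2L})$, with $G=1$.

Suppose that $(*_k)$ holds. Since $H_k$ has stable rank one and right invertibility is an open condition, one may take $G$ invertible. Then $T'=G^{-1}T(G^{-1})^*$ belongs to $(c\oplus S_k)+H_k$, and $(T'\ \ \iota_k)$ is right invertible. Write
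$$T'=\begin{pmatrix}T''&X\\X^*&\ast\end{pmatrix},$$
where $X$ is a column of length $k$. Deleting the last row, one sees that $(T''\ \ X)$ is right invertible. If $k\geq2$, then $G'=1+(X-\iota_{k-1})\iota_{k-1}^*$ belongs to $1+H_{k-1}$ and $G'\iota_{k-1}=X$, so that $(*_{k-1})$ holds. At $k=1$, one obtains a self-adjoint $c_1\in c+\Her(h)$ and an element $X\in\overline{hAp}$ such that $c_1^2+XX^*$ is invertible.

Choose $0<\gamma\leq\eps$ with $c_1^2+XX^*\geq2\gamma^2$, and put $g=(\gamma-|c_1|)_+$. Then $gXX^*g\geq\gamma^2g^2$, and so $g\precsim p$.

It remains to control the norm. Put $c_\pm=(\pm c-\eps)_+$ and $\sigma(t)=\max(-\eps,\min(\eps,\eps t/\gamma))$. Since $c_\pm$ annihilate $\Her(h)$ and commute with $c$, one has $\sigma(c_1)c_\pm=\sigma(c)c_\pm=\pm\eps c_\pm$. Hence $c'=c_+-c_-+\sigma(c_1)$ belongs to $c+A$, is within $2\eps$ of $c$, and satisfies
$$(\eps-|c'|)_+=\eps-|\sigma(c_1)|=(\eps/\gamma)g\precsim p,$$
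as desired.
\end{proof}

For the rest of this section, let $A$ be simple, non-elementary, and of stable rank one. Finitely many non-zero positive elements of $A$ have a non-zero common lower bound for $\precsim$. By Glimm's lemma, for each non-zero $p\in A_+$ there are non-zero $p_n\in A_+$ with $p_0=p$ and $2[p_{n+1}]\leq[p_n]$.

Let $J_0$ consist of the bounded sequences $(x_n)$ in $A$ for which there is $k$ such that $[|x_n|]\leq k[p_n]$ for all $n$. This is a self-adjoint ideal of $l^\infty(A^\dagger)$, and each of its elements satisfies $|x_n|\precsim p_1$ for large $n$. Put
\begin{equation}\label{defn-Q}
Q=l^\infty(A^\dagger)/\overline{J_0},
\end{equation}
and map $A^\dagger$ to $Q$ by constant sequences.

\begin{cor}\label{Q-rr}
The C*-algebra $Q$ has real rank zero.
\end{cor}

\begin{proof}
Given a bounded self-adjoint sequence $(c_n)$, move each scalar part by at most $\eps$ so that it has modulus at least $\eps$. Then apply Theorem \ref{gap} with $p_n$. The resulting sequence is within $3\eps$ of $(c_n)$, and its image $c'\in Q$ satisfies $|c'|\geq\eps$.
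\end{proof}

\begin{cor}\label{local-18}
If the quasitraces of $A$ are traces, then $A$ is locally $18$-generated.
\end{cor}

\begin{proof}
It is enough to treat $A^\dagger$, since one can then subtract the scalar parts of the generators. Let $x_1,\dots,x_m\in A^\dagger$ be unitaries, let $\eps>0$, and put $\delta=\eps/(3m)$. Choose $d\in A_+$ with infinite spectrum, and non-zero orthogonal positive elements $d_1,\dots,d_m\in\Cs(d)$. Choose $p\neq0$ with $p\precsim d_j$ for all $j$, and form $Q$.

By Theorem \ref{trace-gen}, there are a $6$-tuple $z$ in $Q_\sa$ and polynomials $P_j$ with $\|x_j-P_j(z)\|_2<\delta$ in $Q$. Lift $z$ to a bounded sequence of self-adjoint tuples $z^{(n)}$. For some $n$, all the elements
$$y_j=x_j-P_j(z^{(n)})$$
satisfy $\|y_j\|_2\leq\delta$ in $A^\dagger$. Indeed, otherwise choose $\tau_n\in\T(A^\dagger)$ violating this for each $n$. Their limit along a free ultrafilter vanishes on $J_0$, since $\mathrm d_{\tau_n}(p_n)\leq2^{-n}$. It therefore defines a tracial state of $Q$, which contradicts the choice of $z$.

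Fix these $y_j$. By Lemma \ref{stable-comp}, the inequality \eqref{multiple} holds in $A^\dagger$, and hence in $Q$. Apply Theorem \ref{storage} in $Q$, lift the seven generators, and evaluate at a sufficiently large coordinate. This gives a $7$-generated sub-C*-algebra $B\subseteq A^\dagger$ and elements $r_j\in A$ such that
$$\dist(y_j-r_j,B)<2\eps\quad\text{and}\quad|r_j|\precsim p.$$
Since $|r_j|\precsim d_j^3$, there are $s_j,t_j\in A$ with $\|r_j-s_jd_j^3t_j\|<\eps$. Put $s=\sum_js_jd_j$ and $t=\sum_jd_jt_j$, so that $sd_jt=s_jd_j^3t_j$. Each $x_j$ is then within $3\eps$ of $\Cs(z^{(n)},B,d,s,t)$, which has $6+7+5$ self-adjoint generators.
\end{proof}

\section{Simple C*-algebras of stable rank one are singly generated}

Let $A$ be simple, non-elementary, and of stable rank one. Two standard consequences of stable rank one will be used. If $a\precsim b$, then $a=w^*w$ for some $w$ with $ww^*\in\Her(b)$ (\cite[Theorem 3]{CEI}). If $[a]+[c]\ll[b]+[c]$, then $a\precsim b$ (\cite[Theorem 4.3]{RW}).

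Given a non-zero $p\in A_+$, call $u\in A$ \emph{small} if $|u|\precsim p$. Adjoints of small elements, and their products with elements of $A^\dagger$, are small. The first lemma below divides the spectrum of $a$ into small pieces, and the second uses $b$ to connect each piece to a fixed hereditary sub-C*-algebra.

\begin{lem}\label{windows}
Let $a\in A_\sa$, let $\mathcal F\subseteq A$ be finite, and let $\eta>0$. There are $a'\in A_\sa$ with $\|a'-a\|<\eta$, and a finite open cover of $\mathbb R$ with a member $U_0\subseteq(-\eta,\eta)$, such that the following statements hold for every continuous $g:\mathbb R\to[0,1]$.
\begin{enumerate}
\item If $g$ is supported in a member other than $U_0$, then $g(a')$ is small.
\item If $g$ is supported in $U_0$ and $x\in\mathcal F$, then $\|g(a')(x-u)\|<\eta$ for some small $u$.
\end{enumerate}
\end{lem}

\begin{proof}
Form $Q$ as in \eqref{defn-Q}. The hereditary sub-C*-algebra of $Q$ generated by $A$ has real rank zero, and lies in the ideal generated by $p_1$. By refinement, each of its projections is a sum of projections Cuntz subequivalent to $p_1$. Hence it contains orthogonal projections $e_1,\dots,e_N\precsim p_1$, with sum $e$, such that $\|(1-e)x\|<\eta$ for $x\in\mathcal F$, and such that $\bar a=\sum_i\lambda_ie_i$ is within $\eta$ of $a$ for some distinct non-zero real $\lambda_i$. Lift $\bar a$ to a sequence $(a_n)$ in $A_\sa$ with $\|a_n-a\|<\eta$.

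Put $\lambda_0=0$. For $0\leq i\leq N$, choose continuous functions $\psi_i:\mathbb R\to[0,1]$ with disjoint supports, such that $\psi_i=1$ on an open neighbourhood $U_i$ of $\lambda_i$, where $U_0\subseteq(-\eta,\eta)$. Choose a continuous $\psi_{N+1}:\mathbb R\to[0,1]$ which vanishes at all the $\lambda_i$ and equals $1$ on an open set $U_{N+1}$ completing the cover.

For $i\geq1$, the element $\psi_i(\bar a)$ is $e_i$ or $0$, and so has the form $vp_1v^*$ in $Q$. Lifting this relation gives $(j_n)\in J_0$ such that
$$(\psi_i(a_n)-1/2)_+\precsim p_1\oplus|j_n|.$$
The right side is subequivalent to $p$ for large $n$. If $g$ is supported in $U_i$, then $g\leq2(\psi_i-1/2)_+$, which gives (1) with $a'=a_n$. Since $\psi_0(\bar a)=1-e$, each $\psi_0(a_n)x$, $x\in\mathcal F$, is within $\eta$ of a small element for large $n$. If $g$ is supported in $U_0$, then $g=g\psi_0$, which gives (2).
\end{proof}

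\begin{lem}\label{connect}
Let $d\in A_+$ satisfy $2[p]\ll[d]$, and let $u\in A$ be small. Let $g\in A^\dagger$ be a positive contraction with $gd=0$ and $gu=u$. Let $b\in A_\sa$ and $\eta>0$, and suppose that $gb$ is within $\eta$ of a small element. There is a contraction $y\in\overline{dA}$ with $y^*\in\overline{uA}$ such that, for all $t>0$,
$$\big\|u-t^{-1}g\big(b+t(y+y^*)\big)yu\big\|\leq(\eta+2\eta/t)\|u\|.$$
\end{lem}

\begin{proof}
Let $\beta$ be small with $\|gb-\beta\|\leq\eta$, and put
$$d_0=(d^2-\eta^{-2}d\beta^*\beta d)_+\in\Her(d).$$
Then $2[p]\ll[d]\leq[d_0]+[p]$, and so $p\precsim d_0\sim dd_0d$. Choose a positive contraction $e\in\Cs(uu^*)$ with $\|eu-u\|\leq\eta\|u\|$. Since $e\precsim dd_0d$, one has $e=y^*y$ for some $y\in\overline{dd_0A}$.

For $z=dd_0x$ with $x\in A$, one has $z^*(1-\eta^{-2}\beta^*\beta)z=x^*d_0^3x\geq0$. Hence $\|\beta y\|\leq\eta$, and $\|gby\|\leq2\eta$. Since $gy=0$ and $gy^*=y^*$,
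$$g\big(b+t(y+y^*)\big)y=gby+te,$$
and the estimate follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-sr}]
Elementary C*-algebras are covered by Theorem \ref{main-rr}, so let $A$ be non-elementary. Let $a,b\in A_\sa$, and let $x\in A$ be a positive contraction. After a small perturbation and a change of sign, one may assume that $\lambda=\|a\|$ is non-zero and belongs to the spectrum of $a$. Let $0<\eps<\min(1/8,\lambda/2)$. We shall find a pair within $5\eps$ of $(a,b)$ which generates $x^2$ to within $25\eps$. This implies that the sets \eqref{open-set} are dense.

\emph{Step 1: a region where $b$ is scalar.} Put $k=(a-\lambda+\eps)_+$, and let $\mu$ be the least real number with $k(\mu-b)k\geq0$. Then $k_0=(k(b-\mu+\eps)k)_+$ is non-zero. As in the proof of Lemma \ref{connect}, one has
$$-\eps z^*z\leq z^*(b-\mu)z\leq0,\quad z\in\overline{kk_0A}.$$
Choose a positive contraction $c\in\Her(kk_0k)$ with infinite spectrum, and put $a_0=a-k+\eps c$. Since $a-k$ acts as the scalar $\lambda-\eps$ on $\Her(k)$, one has $(a_0-\lambda+\eps)_+=\eps c$. Also, $\|a_0-a\|\leq\eps$.

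In $(\lambda-\eps,\infty)$, choose disjoint compact intervals $I_0,\dots,I_{37}$, in increasing order, whose interiors meet the spectrum of $a_0$. Choose an open interval $R$ containing $I_0,\dots,I_{36}$, whose closure lies in $(\lambda-\eps,\infty)$ and misses $I_{37}$. Let $f:\mathbb R\to[0,1]$ be continuous, equal to $1$ on $R$ and to $0$ on $(-\infty,\lambda-\eps]$. Then $\|f(a_0)(b-\mu)f(a_0)\|\leq\eps$. Choose continuous $f_j\geq0$ supported in $I_j$ with $\|f_j(a_0)\|=1$, and non-zero $d',p\in A_+$ such that
$$2[p]\ll[d']\leq[(f_j(a_0)-1/2)_+],\quad0\leq j\leq37.$$

Apply Lemma \ref{windows}, for this $p$, to $a_0$ and $\{b,x\}$. Take $\eta\leq\eps^2$ so small that the resulting element $a_1$ satisfies $d'\precsim f_j(a_1)$ for all $j$, and that
$$b_1=b-f(a_1)(b-\mu)f(a_1)$$
is within $2\eps$ of $b$. The element $a_1$ is now fixed, and we write $g$ for $g(a_1)$ when $g$ is a function. Note that $b_1$ belongs to the closed affine space
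$$\mathcal B=\{b'\in A_\sa:\ g(b'-\mu)g'=0\text{ for all }g,g'\in\mathrm C_0(R)\}.$$
Choose a positive $d\in\Her(f_0)$ with $[d]=[d']$, and put $D=\Her(d)$.

\emph{Step 2: connecting $x$ to $D$.} For $b'\in\mathcal B$ and $e\in A_+$, let $K(b',e)$ be the closed linear span of $\Cs(1,a_1,b')eA$. It is a right ideal of $A$. The distance from a fixed element to $K(b',e)$ is upper semicontinuous in $b'$.

Use the cover from Lemma \ref{windows} to choose continuous functions $g_i,g_i^+:\mathbb R\to[0,1]$, $0\leq i\leq N$, such that $g_i^+g_i=g_i$ and $\sum_ig_i(a_1)=1$ in $A^\dagger$. Require that $g_0^+$ be supported in $U_0$. For $i\geq1$, require that $g_i^+(a_1)$ be small, and that the support of $g_i^+$ have diameter less than $\dist(R,I_{37})$.

The element $g_0^+b_1=g_0^+b$ is within $\eta$ of a small element, and $g_0x$ is within $\eta$ of a small element $u\in g_0A$. Apply Lemma \ref{connect} to $d$, $u$, $g_0^+$, and $b_1$, with $t=\eps$. Since $y$ annihilates $\mathrm C_0(R)$ on the right, the element $b_2=b_1+\eps(y+y^*)$ belongs to $\mathcal B$. Moreover,
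\begin{equation}\label{zero-window}
\dist(g_0x,K(b_2,d))\leq\eta+2(\eta+2\eta/\eps)<8\eps.
\end{equation}

Let $i\geq1$, and suppose first that the support of $g_i^+$ misses $R$. For any $b'\in\mathcal B$, the element $g_i^+b'$ is small. So Lemma \ref{connect} applies to $d$, $g_i$, $g_i^+$, and $b'$ with an arbitrarily small tolerance, chosen after $t$. The perturbations again stay in $\mathcal B$. Thus, for each $\gamma>0$, the condition $\dist(g_i,K(b',d))<\gamma$ defines a dense open subset of $\mathcal B$. Hence $g_i\in K(b',d)$ for generic $b'\in\mathcal B$. This case includes every $g_i$ whose support meets $I_{37}$. So, for generic $b'$, one has $f_{37}\in K(b',d)$, and therefore $K(b',f_{37})\subseteq K(b',d)$.

For the remaining $i\geq1$, the support of $g_i^+$ misses $I_{37}$. Use the same argument with $f_{37}$ in place of $d$. The perturbations stay in $\mathcal B$, because now $\mathrm C_0(R)$ annihilates $y$ on the left. Hence $g_i\in K(b',f_{37})$ for generic $b'$.

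By Baire's theorem and \eqref{zero-window}, there is $b_3\in\mathcal B$, arbitrarily close to $b_2$, such that $\dist(x,K(b_3,d))<8\eps$. Choose a finite sum $x'=\sum_lc_ldx_l$ within $8\eps$ of $x$, where $c_l\in\Cs(1,a_1,b_3)$ and $x_l\in A$. Then $\|x^2-x'x'^*\|\leq24\eps$, and $x'x'^*$ belongs to the C*-algebra generated by $a_1$, $b_3$, and the finitely many elements $dx_lx_{l'}^*d$ of $D$.

\emph{Step 3: storing generators for $D$.} Apply Corollary \ref{local-18} to $D$, and take positive and negative parts. This gives $z_1,\dots,z_{36}\in D_+$ with
$$\dist\big(x^2,\Cs(a_1,b_3,z_1,\dots,z_{36})\big)<25\eps.$$
Since $z_j\precsim d\precsim f_j$, there are $y_j\in\overline{f_jAf_0}$ with $y_j^*y_j=z_j$. For small $t>0$, put
$$b_4=b_3+t\sum_{j=1}^{36}(y_j+y_j^*).$$
Choose functions $f_j^+\in\mathrm C_0(R)$, $0\leq j\leq36$, with disjoint supports and with $f_j^+=1$ on $I_j$. Since $b_3\in\mathcal B$, one has $f_j^+b_4f_0^+=ty_j$ for $j\geq1$. Thus $\Cs(a_1,b_4)$ contains all the $y_j$, and hence the $z_j$ and $b_3$. The pair $(a_1,b_4)$ has the desired properties.
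\end{proof}

\begin{rem}
Simplicity cannot be omitted from Theorem \ref{main-sr}: as noted in \cite{ELN-Z}, the algebra $\mathrm C(X)$ of a non-planar finite graph is not singly generated. The hypothesis on quasitraces is a restriction, since a $2$-quasitrace which is not a trace has been announced in \cite{OpenAI-qt}. The arguments above do not decide whether this hypothesis can be removed.
\end{rem}

\appendix

\section{Proof of Theorem \ref{split}}

\begin{lem}\label{full-small}
Let $I$ be a C*-algebra of real rank zero with a full projection $e$, and with no non-zero representation of dimension less than $n$. Then $I$ contains $n$ mutually orthogonal equivalent full projections.
\end{lem}

\begin{proof}
Call a projection \emph{good} if $I$ contains $n$ orthogonal projections equivalent to it.

Let $\pi$ be an irreducible representation of $I$. By Kadison's transitivity theorem and real rank zero, there are orthogonal projections $e_1,\dots,e_n\in I$ outside $\ker\pi$. If $r,r'$ are projections outside $\ker\pi$, choose $y\in r'Ir$ with $\|\pi(y)\|=1$. Then $\Her((y^*y-1/2)_+)$ contains a projection outside $\ker\pi$, which is subequivalent to both $r$ and $r'$. Repeating this with $e_1,\dots,e_n$, one obtains a good projection outside $\ker\pi$. So the good projections generate $I$ as a closed ideal.

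Let $p$ and $p'$ be good. Choose a projection $r\in I$ and a class $\zeta$ with $n[p']\leq[r]=n[p]+\zeta$. By refinement, $[p']=\xi_j+\zeta_j$ for $j=1,\dots,n$, where $\sum_j\xi_j\leq n[p]$ and $\sum_j\zeta_j\leq\zeta$. By (R2), there are commuting projections $b_j\leq p'$ with $[b_j]=\zeta_j$ and $[p'-b_j]=\xi_j$. Their product $p''$ satisfies $n[p'']\leq\zeta$, and $p'-p''$ belongs to the ideal generated by $p$. Hence there is a good projection of class $[p]+[p'']$, and its ideal contains both $p$ and $p'$.

The ideals generated by single good projections thus form a directed family with dense union. One of them contains the projection $e$, and so equals $I$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{split}]
Let $J$ be the common kernel of the representations of $A$ of dimension less than $n$. Every finite subset of $A/J$ lies in a separable subhomogeneous sub-C*-algebra of real rank zero, and such an algebra is AF (\cite{BE}). Since $A$ has real rank zero, finite systems of matrix units lift from $A/J$ to $A$ (see \cite{BP} and \cite[Chapter 9]{Effros}). Hence there is a finite-dimensional sub-C*-algebra $F\subseteq A$, to which we adjoin $1$, such that each $x\in\mathcal F$ is within $\eps/2$ of an element $f_x+y_x$ with $f_x\in F$ and $y_x\in J$. If $x\in J$, take $f_x=0$ and $y_x=x$.

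Every closed ideal $I$ of $A$ has an approximate unit of projections commuting with $F$. Indeed, take $\sum_{\alpha,j}e^\alpha_{j1}p_\alpha e^\alpha_{1j}$, where $p_\alpha$ runs through an approximate unit of projections of $e^\alpha_{11}Ie^\alpha_{11}$.

Choose a projection $e\in J$ which is nearly a unit for the $y_x$, and let $I\subseteq J$ be the closed ideal it generates. Irreducible representations of $I$ extend to $A$, and so have dimension at least $n$. By Lemma \ref{full-small}, $I$ contains $n$ orthogonal copies of a full projection $p$. Choose a projection $q\in I$ which commutes with $F$ and is nearly a unit for $e$ and for these copies. Then $n[p]\leq[q]$, and the required approximations hold with $F_0=(1-q)F$.

It remains to see that $qAq$ is $n$-large. By fullness and refinement, $q$ is the sum of $n$ copies of $p$ and finitely many projections equivalent to subprojections $d_l$ of $p$. By (R2), the $d_l$ may be chosen to commute. Then $q$ is a sum of copies of the minimal projections of the finite-dimensional abelian algebra generated by $p$ and the $d_l$, and each of these occurs at least $n$ times. The corresponding matrix units span the desired sub-C*-algebra.
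\end{proof}

\end{document}
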